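\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Weak hyperplane defects pin longest chains in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every dimension $d\geq 2$, the time constant of Poisson directed last passage percolation strictly increases when extra points of arbitrarily small intensity are placed on a hyperplane containing the direction of travel. For $d=2$ this is the theorem of Basu, Sidoravicius and Sly that accompanied their solution of the slow bond problem, and its proof relied on exact solvability. For $d\geq3$, where no exact solution is known, the result is new. In three dimensions it confirms, for this model, a 1993 prediction of Balents and Kardar.
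\end{abstract}

\section{Introduction}

The longest chain problem is the Poisson version of directed last passage percolation (DLPP). For $u,v\in\R^d$, write $u<v$ (resp.~$u\leq v$) if the inequality holds in every coordinate, and let $(u,v]=\{w: u<w\leq v\}$. A \emph{chain} is a finite set that is totally ordered by $<$, and $\ell(S)$ denotes the largest size of a chain in $S$. Given a Poisson process $\Pi$ of unit intensity on $\R^d$, set
\[
L(u,v)=\ell\big(\Pi\cap(u,v]\big),\qquad L_n=L(0,n\one),\qquad \one=(1,\dots,1).
\]
The law of $L(u,v)$ depends only on the volume of $(u,v]$. Bollob\'as and Winkler~\cite{BW} showed that $L_n/n$ converges to a constant $c_d\in(0,\infty)$, so the time constant in direction $v\geq 0$ is
\[
g(v)=c_d(v_1\cdots v_d)^{1/d}.
\]
This function solves the Hamilton-Jacobi equation $g_{v_1}\cdots g_{v_d}=(c_d/d)^d$. Macroscopic inhomogeneities, even discontinuous ones, only change the coefficients of the limiting equation. This was proved for chains by Calder, Esedo\=glu and Hero~\cite{CEH}, and for planar lattice DLPP by Calder~\cite{Calder}.

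Two problems lie outside the theory of~\cite{Calder} and are discussed at the end of that paper. One is the effect of a source carried by the diagonal, which is the slow bond problem of Janowsky and Lebowitz~\cite{JL}. The other is dimension $d\geq3$, where there are no exact formulas. We consider the two together, and ask whether a weak source on a hyperplane is macroscopically visible or is drowned out by the randomness in the bulk.

In the plane, Basu, Sidoravicius and Sly~\cite{BSS} proved that the source is always visible, both for chains and for exponential DLPP. The question is delicate. For exponential DLPP the effect is smaller than any power of the strength of the source~\cite{SSZ}, and in the symmetrized chain problem a weak source has no effect at all~\cite{BR}. The proof in~\cite{BSS} uses planarity, together with the Tracy-Widom asymptotics~\cite{BDJ} and moderate deviation estimates supplied by exact solvability. In three dimensions, Balents and Kardar~\cite{BaK} predicted that a directed line in a random medium is always bound to a planar defect, although it escapes from a weak linear defect. We are not aware of a previous proof of the first statement for any last passage model in dimension $d\geq3$.

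\subsection{Main result}

Let $H$ be a hyperplane through the origin. Let $\Sigma$ be a Poisson process on $H$, independent of $\Pi$, whose intensity is $\lambda$ times surface measure. For $v\in H$ with $v>0$, the limit
\[
g_\lambda(v)=\lim_{n\to\infty}\frac1n\,\ell\big((\Pi\cup\Sigma)\cap(0,nv]\big)
\]
exists almost surely and in $L^1$ by the superadditive ergodic theorem. It is finite, since deleting a suitable coordinate maps $\Sigma$ to a homogeneous Poisson process on $\R^{d-1}$.

\begin{theorem}\label{thm:main}
Let $d\geq2$, let $H$ be a hyperplane through the origin, and let $v\in H$ with $v>0$. Then
\[
g_\lambda(v)>g(v)\qquad\text{for every }\lambda>0.
\]
\end{theorem}

Removing the points of $\Sigma$ from a chain leaves a chain in $\Pi$. So Theorem~\ref{thm:main} says that longest chains are pinned: almost surely, each of them has at least $(g_\lambda(v)-g(v)-o(1))n$ points on $H$. It also shows that the Hamilton-Jacobi limit $g$ fails for every $\lambda>0$, even though the extra points are a vanishing fraction of the total.

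A volume preserving diagonal map sends $v$ to a multiple of $\one$, and sends $(H,\lambda)$ to another pair of the same kind. We therefore assume from now on that $v=\one$ and $H=\nu^\perp$, where $\nu$ is a unit vector orthogonal to $\one$.

The overall strategy is that of~\cite{BSS}. We take from that paper the ideas of averaging over translates of the defect, of collecting gains from nearly optimal paths on many scales, and of producing such paths by barriers and resampling. Three inputs of that strategy come from exact solvability, and we must replace them: fluctuations of order at most $n^{1/3}$, with no logarithmic loss, and lower bounds for each of the two tails on that scale. For $d\geq3$ the classical concentration bounds~\cite{BB,Tal} are on the scale $n^{1/2}$, and recent work on rotationally invariant first passage percolation~\cite{ABR,BSS2} reaches $n^{1/2-\eps}$. We obtain the first input from a monotonicity formula. We do not expect the other two to be true when $d\geq3$, but we show that they \emph{would} be true if the defect were invisible, and this suffices. We also construct the nearly optimal paths without using planarity.

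Section~\ref{sec:fluct} contains the fluctuation estimates, with one technical proof postponed to the appendix. In Section~\ref{sec:tails} we assume that the defect is invisible and deduce the two tail bounds. Section~\ref{sec:detours} constructs the nearly optimal paths, and Section~\ref{sec:proof} derives the contradiction.

\subsection{A formal scaling argument}

Suppose that $L_n$ fluctuates on a scale $\sigma$, and that a longest chain wanders a distance $w$ from the diagonal. The curvature of $g$ suggests $w^2/n\approx\sigma$. We show below that moving the starting point by $r$ changes the length of a longest chain by $O(\sqrt r)$, which suggests $\sigma^2\lesssim w$. Hence $\sigma\lesssim n^{1/3}$ and $w\lesssim n^{2/3}$. The chain spends time $n/w\gtrsim n^{1/3}$ near $H$, so it can collect about $\lambda n^{1/3}$ extra points. By superadditivity, the time constant increases as soon as the expected gain exceeds $c_dn-\E L_n\lesssim n^{1/3}$. For small $\lambda$ we are thus short by a constant factor. We recover it by finding a further gain of order $n^{1/3}$ on each of a large number of scales. This discussion is only a guide, and is not used in the proofs.

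\section{Fluctuation estimates}\label{sec:fluct}

We write $v=\tau(v)\one+\xi(v)$, where the \emph{time} $\tau(v)$ is the average of the coordinates of $v$, and the \emph{position} $\xi(v)$ lies in $E=\one^\perp$. Note that $|\xi(v)|\leq\tau(v)$ implies $v\geq0$, which in turn implies $|\xi(v)|\leq d\tau(v)$. Taylor expansion and the arithmetic-geometric mean inequality give $\kappa_1,\kappa_2>0$ such that for nonzero $v\geq0$,
\begin{equation}\label{eq:curv}
\kappa_1\frac{|\xi|^2}{\tau}\leq c_d\tau-g(v)\leq\kappa_2\frac{|\xi|^2}{\tau},\qquad
c_d\tau-g(v)=\frac{c_d}{2d}\frac{|\xi|^2}{\tau}+O\Big(\frac{|\xi|^3}{\tau^2}\Big).
\end{equation}
We fix a lattice $\Lambda\subset E$ such that every point of $E$ is within distance $1$ of $\Lambda$.

We set $L(u,v)=-\infty$ unless $u\leq v$, so that $L(u,v)\geq L(u,w)+L(w,v)$ always. A \emph{geodesic} from $u$ to $v$ is a longest chain in $(u,v]$. We identify it with the polygonal curve through $u$, its points, and $v$. Equality holds in the last inequality for every $w$ on this curve.

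The constants $c,C>0$ may change from line to line. For a family of random variables $Y$ and scales $s>0$, we write $Y\leq\O(s)$ if, for every $\theta>0$, the expectations $\E e^{\theta Y/s}$ are bounded over the family.

We use three standard facts about Poisson processes. The Mecke formula~\cite[Theorem 4.4]{LP} states that the expected sum of $\Phi(p_1,\dots,p_k,\Pi)$ over $k$-tuples of distinct points of $\Pi$ equals $\int\E\Phi(p_1,\dots,p_k,\Pi\cup\{p_1,\dots,p_k\})\,dp$. The Harris inequality~\cite[Theorem 20.4]{LP} states that decreasing events are positively correlated. The BK inequality~\cite{vdB} states that two increasing events in a bounded region occur on disjoint sets of points with probability at most the product of their probabilities.

\subsection{Dependence on the starting point}

For $a\in E$ define
\[
S_a=\{v>a:\tau(v)\leq n\},\qquad T_n(a)=\ell(\Pi\cap S_a),\qquad T_n=T_n(0).
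\]
The simplex $S_a$ lies in a cube of side $dn$, so counting chains gives
\begin{equation}\label{eq:crude}
\P(T_n\geq k)\leq (dn)^{dk}/(k!)^d\leq (edn/k)^{dk}.
\end{equation}

\begin{proposition}\label{prop:incr}
For $n\geq1$, $a,b\in E$ and $|\theta|\leq1$,
\[
\E\exp\big(\theta(T_n(a)-T_n(b))\big)\leq\exp\big(C\theta^2|a-b|\big).
\]
\end{proposition}

\begin{proof}
By symmetry we may take $\theta>0$. Set $\zeta=e^\theta$, $T^1=T_n(a)$, $T^2=T_n(b)$ and $\Delta=T^1-T^2$. Let $\alpha_i(v)\in\{0,1\}$ be the increase in $T^i$ when $v$ is added to $\Pi$, and define
\[
P(v)=\E\big[\zeta^{\Delta-\alpha_2(v)}\alpha_1(v)\big],\qquad Q(v)=\E\big[\zeta^{\Delta}\alpha_1(v)\big].
\]
These functions vanish outside $S_a$ and satisfy $P\leq Q\leq\zeta P$. Both have the form $\rho(v)=\E[\zeta^\Delta w(\alpha(v))]$ with $w(0,\cdot)=0$ and $w(1,0)=1$. For $P$ we have $w(1,1)=1/\zeta$, and for $Q$ we have $w(1,1)=1$. The proof has three steps.

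\medskip
1. Fix a coordinate $j$ and write $v=(r,y)$, with $r=v_j$ and $y\in\R^{d-1}$. We claim that for $r\neq b_j$,
\begin{equation}\label{eq:mono}
\int\partial_rP(r,y)\,dy\leq0\leq\int\partial_rQ(r,y)\,dy,
\end{equation}
where the integrals are over $\{y:(r,y)\in S_a\}$.

Away from $r=b_j$, the vector $\alpha(r,y)$ changes only when $r$ passes the $j$th coordinate of a point of $\Pi\cap(S_a\cup S_b)$. When $r$ increases by $\delta$, configurations in which it passes two or more points contribute $O(\delta^2)$, because $|\Delta|$ is bounded by a Poisson variable. By the Mecke formula, $\rho(\cdot,y)$ is Lipschitz on either side of $b_j$, and
\[
\partial_r\rho(r,y)=\int G(y',y)\,dy',
\]
where $G(y',y)$ is the expected change in $\zeta^\Delta w(\alpha)$ as the test point $(r,y)$ passes an additional point at $(r,y')$. We may let both $y$ and $y'$ range over the slice of $S_a\cup S_b$, since $G(y',y)=0$ when $(r,y)\notin S_a$. Also, $G$ vanishes unless $y$ and $y'$ are comparable. It therefore suffices to find the sign of $G(y',y)+G(y,y')$ for $y'<y$.

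Let $\alpha'=\alpha(r,y')$ and $\alpha=\alpha(r,y)$. Adding both points increases $(T^1,T^2)$ by the coordinatewise maximum $\alpha\vee\alpha'$ if they are incomparable. Let $\gamma$ be the increase if instead $(r,y')$ is declared to precede $(r,y)$. The two points become comparable when the one at $y$ passes the one at $y'$, and cease to be comparable in the opposite case. Hence $G(y',y)+G(y,y')$ is the expectation of
\begin{equation}\label{eq:swap}
\zeta^{\Delta+\alpha'_1-\alpha'_2}\big[w(\gamma-\alpha')-w(\alpha\vee\alpha'-\alpha')\big]
-\zeta^{\Delta+\alpha_1-\alpha_2}\big[w(\gamma-\alpha)-w(\alpha\vee\alpha'-\alpha)\big].
\end{equation}
This is zero if $\gamma=\alpha\vee\alpha'$ or if $\alpha=\alpha'$. Suppose that neither holds.

Let $h_1(y)=L(a,(r,y))$ and $h_2(y)=L(b,(r,y))$, and let $f(y)$ be the length of a longest chain in $\{u>(r,y):\tau(u)\leq n\}$. The $h_i$ are nondecreasing and $f$ is nonincreasing. We have
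\[
T^i+\alpha_i=\max\{T^i,\ h_i(y)+1+f(y)\},
\]
the same formula for $\alpha'_i$ with $y'$ in place of $y$, and
\[
T^i+\gamma_i=\max\{T^i+\alpha_i,\ T^i+\alpha_i',\ h_i(y')+2+f(y)\}.
\]
Choose $i$ with $\gamma_i>\alpha_i\vee\alpha_i'$. Since lengths are integers, this forces $f(y)=f(y')$ and $h_i(y)=h_i(y')$, so that $\alpha_i=\alpha_i'=\gamma_i-1$. Let $k$ be the other index. From $f(y)=f(y')$ we get $\alpha_k\geq\alpha_k'$, and therefore $\alpha'_k=0$ and $\alpha_k=1$. Moreover $\gamma_k=1$, since otherwise the argument just given would yield $\alpha_k=\alpha_k'$. Thus \eqref{eq:swap} equals
\[
\zeta^{\Delta+\alpha_1}\big(w(1,1)-1/\zeta\big)\quad\text{if }i=1,\qquad
\zeta^{\Delta-\alpha_2}\big(w(1,1)-1\big)\quad\text{if }i=2.
\]
Both expressions are nonpositive for $P$ and nonnegative for $Q$. This proves \eqref{eq:mono}. When $r$ passes $b_j$, only $\alpha_2$ can change, and it can only increase. So $Q$ is continuous there, and any jump of $P$ is downward.

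\medskip
2. Let $\rho_j=\int\rho(a_j+,y)\,dy$ be the integral of $\rho$ over the $j$th side face of $S_a$. Let $\rho_*$ be its integral over the top face $\{\tau=n\}$ with respect to $dy$. This measure is $d^{-1/2}$ times surface measure, so it does not depend on $j$. Integrating \eqref{eq:mono} in $r$ gives
\begin{equation}\label{eq:faces}
P_*\leq P_j\leq Q_j\leq Q_*\leq\zeta P_*\qquad\text{for every }j.
\end{equation}
If we multiply \eqref{eq:mono} by $r-a_j$ before integrating, we find that the integral of $(v_j-a_j)P$ over the top face is at most $\int_{S_a}P\,dv$. Summing over $j$ gives $nP_*\leq\int_{S_a}P\,dv$. By the Mecke formula, the last integral is $\zeta^{-1}\E[\zeta^\Delta N]$, where $N\leq T^1$ is the number of points that lie on every longest chain in $S_a$. By Jensen's inequality $\E\zeta^\Delta\geq1$, so \eqref{eq:crude} gives
\begin{equation}\label{eq:top}
nP_*\leq e^2dn\,\E\zeta^\Delta+\E\big[T^1e^{T^1};\,T^1>e^2dn\big]\leq Cn\,\E\zeta^\Delta.
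\end{equation}

\medskip
3. Let $a=b+sx$ with $x\in E$ and $s>0$. As $s$ varies, the $j$th side face of $S_a$ moves inward at speed $x_j$, and $a_j\neq b_j$ whenever this speed is nonzero. When a point $v$ leaves $S_a$, the value of $\zeta^\Delta$ drops by $(\zeta-1)\zeta^{\Delta-\alpha_2(v)}\alpha_1(v)$, where $\Delta$ is now computed without $v$. The Mecke formula therefore gives, as in Step 1,
\[
\frac{d}{ds}\E\zeta^\Delta=-(\zeta-1)\sum_jx_jP_j=-(\zeta-1)\sum_jx_j(P_j-P_*).
\]
Here we used $\sum_jx_j=0$. By \eqref{eq:faces} and \eqref{eq:top}, the right side is at most $C(\zeta-1)^2|x|\,\E\zeta^\Delta$. Since $\E\zeta^\Delta\to1$ as $s\to0$, Gronwall's inequality completes the proof.
\end{proof}

\subsection{Cube root bound}

We now combine Proposition~\ref{prop:incr} with the curvature of $g$. Comparing passage times from well separated starting points is a device from the study of the KPZ scaling relation~\cite{Cha}.

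\begin{proposition}\label{prop:cube}
We have $|L_n-c_dn|\leq\O(n^{1/3})$ for $n\geq1$.
\end{proposition}

\begin{proof}
Let $\mu$ be an integer median of $T_n$, and let $q(s)=\P(|T_n-\mu|\geq s)$.

\medskip
1. Set $\eps=c_d/(16d^3)$. We claim that if $r^2/n$ exceeds a large constant, then
\begin{equation}\label{eq:loc}
\P\Big(\exists v:\ \tau(v)=n,\ |\xi(v)|\geq r,\ L(0,v)\geq\mu-\eps r^2/n\Big)\leq2d^2q(\eps r^2/n).
\end{equation}
We may assume $r\leq dn$. Any such $v$ has $v_i-v_j\geq r/\sqrt d$ for some $i,j$. Fix $i,j$ and put $\beta=r/(2d^{3/2}n)$. Let $\tilde\tau$ be the functional obtained from $\tau$ by multiplying the $i$th coordinate by $e^{-\beta}$ and the $j$th by $e^\beta$. Then
\[
\tilde\tau(v)\leq n-\beta rd^{-3/2}+\beta^2n=n-s,\qquad s:=r^2/(4d^3n).
\]
Choose $v$ as a function of $\Pi\cap\{\tau\leq n\}$. Conditionally on these points, the longest chain in $\{u>v:\tilde\tau(u-v)\leq s\}$ has the law of $T_s$, so its length is at least $c_ds/2=2\eps r^2/n$ with probability at least $1/2$. In that case $\{u>0:\tilde\tau(u)\leq n\}$ contains a chain of length at least $\mu+\eps r^2/n$. The longest chain in this simplex has the law of $T_n$, and \eqref{eq:loc} follows.

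\medskip
2. Let $|a-b|=2r$. Suppose that a longest chain in $S_a$ and a longest chain in $S_b$ share a point. They can then be given the same continuation. So some $v$ with $\tau(v)=n$ satisfies $L(a,v)=T_n(a)$ and $L(b,v)=T_n(b)$, and $\xi(v)$ is at distance at least $r$ from $a$ or from $b$. By \eqref{eq:loc} this has probability at most $Cq(\eps r^2/n)$. The BK inequality now gives, for all $k,l$,
\[
\P(T_n(a)\geq k,\ T_n(b)<l)\geq\P(T_n\geq k)\,\P(T_n<l)-Cq(\eps r^2/n).
\]
Apply this to the events $\{T_n(a)\geq\mu+s,\ T_n(b)\leq\mu\}$ and $\{T_n(a)\geq\mu,\ T_n(b)\leq\mu-s\}$, choosing $r$ so that $\eps r^2/n=2s$. For $s$ larger than a constant, Proposition~\ref{prop:incr} yields
\[
q(s)\leq4\P\big(T_n(a)-T_n(b)\geq s\big)+Cq(2s)\leq4e^{-c\psi(s)}+Cq(2s),
\]
where $\psi(s)=\min(s^{3/2}n^{-1/2},s)$. We have $\psi(2s)\geq2\psi(s)$, and $C^kq(2^ks)\to0$ by \eqref{eq:crude}. Iterating, we get $q(s)\leq Ce^{-c\psi(s)}$ for large $n$ and $s\geq n^{1/3}$.

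Next define
\[
U_n=\sup_{\tau(v)=n}\Big\{L(0,v)+\frac{\eps|\xi(v)|^2}{4n}\Big\}\geq T_n.
\]
Decomposing dyadically in $|\xi(v)|$ and using \eqref{eq:loc} gives $\P(U_n>\mu+2s)\leq C\sum_{k\geq0}q(4^ks)$. Any bounded range of $n$ is covered by \eqref{eq:crude}. With $F(n)=\E T_n$, we conclude that
\begin{equation}\label{eq:TU}
|T_n-F(n)|+|U_n-F(n)|\leq\O(n^{1/3}).
\end{equation}

\medskip
3. The function $F$ is superadditive, so $c_*=\lim F(n)/n=\sup F(n)/n$ exists. We claim that
\begin{equation}\label{eq:mean}
c_*n-Cn^{1/3}\leq F(n)\leq c_*n.
\end{equation}
For $z\in\Lambda$, let $f(z)$ be the length of a longest chain in $\{v>(n-1)\one+z:\tau(v)\leq2n-1\}$. Splitting a chain at time $n$ and rounding its position to $\Lambda$, we get
\[
T_{2n-1}\leq U_n+\sup_{z\in\Lambda}\big\{f(z)-c|z|^2/n\big\}+C.
\]
The field $f$ has the law of $T_n(\cdot)$, so Proposition~\ref{prop:incr} gives $\|f(z)-f(z')\|_{L^{4d}}\leq C|z-z'|^{1/2}$ on $\Lambda$. Let $M_r=\max_{|z|\leq r}(f(z)-f(0))$. In dyadic chaining, level $j$ has at most $C2^{jd}$ increments, each over a distance at most $C2^{-j}r$. Hence
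\[
\|M_r\|_{L^{4d}}\leq C\sum_{j\geq0}2^{j/4}(2^{-j}r)^{1/2}\leq C\sqrt r.
\]
We use this at the radii $2^kn^{2/3}$, together with $\E(M_r-s)_+\leq\E M_r^2/s$, and obtain
\[
\E\sup_z\big\{f(z)-f(0)-c|z|^2/n\big\}\leq Cn^{1/3}+C\sum_{k\geq1}\frac{2^kn^{2/3}}{4^kn^{1/3}}\leq Cn^{1/3}.
\]
Thus $F(2n-1)\leq2F(n)+Cn^{1/3}$. Iterating along the sequence $2^k(n-1)+1$ proves \eqref{eq:mean}.

\medskip
4. Let $n\geq2d$ and $n'=n/(2d)$. Choose $v$, as a function of $\Pi\cap\{\tau\leq n'\}$, with $\tau(v)=n'$ and $L(0,v)=T_{n'}$. Then $v\leq n\one/2$, and \eqref{eq:TU} gives $|\xi(v)|^2/n\leq\O(n^{1/3})$. Let $\tilde n^d$ be the volume of $(v,n\one]$. By \eqref{eq:curv}, $n-n'-C|\xi(v)|^2/n\leq\tilde n\leq n-n'$. Hence, by \eqref{eq:TU} and \eqref{eq:mean},
\[
c_*n-L_n\leq Y+\big(c_*\tilde n-L(v,n\one)\big),\qquad Y:=c_*(n-\tilde n)-T_{n'}\leq\O(n^{1/3}).
\]
Given the points up to time $n'$, the variable $L(v,n\one)$ has the law of $L_{\tilde n}$. Fix $\theta,\beta>0$. For $\beta n^{1/3}\leq\theta$, Jensen's inequality gives $\E e^{\beta Y}\leq\exp(C_\theta\beta n^{1/3})$. Since $\tilde n\leq(1-\frac1{2d})n$, induction on $n$ yields
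\[
\E e^{\beta(c_*n-L_n)}\leq\exp(A_\theta\beta n^{1/3})\qquad\text{whenever }\beta n^{1/3}\leq\theta,
\]
for a large constant $A_\theta$. The base case $n\leq 2d$ follows from $L_n\geq0$. So $c_*n-L_n\leq\O(n^{1/3})$. In the other direction, $L_n-c_*n\leq T_n-F(n)\leq\O(n^{1/3})$. In particular $c_*=c_d$.
\end{proof}

\subsection{Uniform estimates}

When we work \emph{at scale $m$}, the pair $(t,x)\in\R\times E$ denotes the point $mt\one+m^{2/3}x$, and we write $u=(t_u,x_u)$. We define the \emph{weight} and the \emph{fluctuation}
\[
W(u,v)=\frac{L(u,v)-c_d\tau(v-u)}{m^{1/3}},\qquad D(u,v)=\frac{L(u,v)-g(v-u)}{m^{1/3}}.
\]
The weight of any other chain in $(u,v]$ is normalized in the same way. The function $W$ is superadditive, and is additive along geodesics. By \eqref{eq:curv}, for $u\leq v$,
\begin{equation}\label{eq:WD}
D(u,v)-\kappa_2\frac{|x_v-x_u|^2}{t_v-t_u}\leq W(u,v)\leq D(u,v)-\kappa_1\frac{|x_v-x_u|^2}{t_v-t_u}.
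\end{equation}
For a bounded interval $J$, let $\Xi_J$ be the least nonnegative number such that
\begin{equation}\label{eq:Xi}
|D(u,v)|\leq\big(\Xi_J+|x_u|+|x_v|\big)\big(t_v-t_u+m^{-1/10}\big)^{1/4}
\end{equation}
for all $u\leq v$ with $t_u,t_v\in J$. It depends only on the points of $\Pi$ with times in $J$.

\begin{lemma}\label{lem:unif}
For each $J$ we have $\Xi_J\leq\O(1)$, uniformly in $m\geq2$.
\end{lemma}

The proof is a chaining argument in the style of~\cite{BSS}, and is given in the appendix. We record two consequences of \eqref{eq:WD} and \eqref{eq:Xi}.

First, let $K\geq1$ and $t\in[1,3]$. If $\Xi_{[0,t]},|x|,|x'|\leq K$, then
\begin{equation}\label{eq:confine}
\text{every geodesic from $(0,x)$ to $(t,x')$ stays within distance $CK$ of the axis.}
\end{equation}
Indeed, its weight is at least $-CK^2$. Splitting it at a point $w$ shows that its weight is at most $C(K+|x_w|)-c|x_w-x|^2$.

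Second, let $m^{-1/10}\leq s\leq1$ and $0\leq t<t'\leq1$. If $|z|,|z'|\leq R$ and $|x-z|,|x'-z'|\leq s$, then superadditivity gives
\begin{equation}\label{eq:back}
W\big((t,x),(t',x')\big)\leq W\big((t-s,z),(t'+s,z')\big)+C\big(\Xi_{[-1,2]}+R+1\big)s^{1/4}.
\end{equation}

\section{Barriers and highways}\label{sec:tails}

For the rest of the proof we fix $\lambda>0$ and assume, for a contradiction, that
\begin{equation}\tag{A}
g_\lambda(\one)=c_d.
\end{equation}
Constants may now depend on $\lambda$ and $H$. We show in this section that (A) forces the medium to contain, on every large scale, regions that are very unfavorable (barriers) and regions that are very favorable (highways).

\subsection{Inserting defect points}

For $y\in\R$ let
\[
L_n^y=\ell\big((\Pi\cup(\Sigma+y\nu))\cap(0,n\one]\big)\geq L_n.
\]
Superadditivity and translation give $k\,\E L^y_n\leq\E L_{kn}^y\leq\E L^0_{kn+2|y|}$. Letting $k\to\infty$ and using (A), we get $\E L_n^y\leq c_dn$. By Proposition~\ref{prop:cube},
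\begin{equation}\label{eq:budget}
\E[L_n^y-L_n]\leq c_dn-\E L_n\leq Cn^{1/3}\qquad\text{for all }y\in\R,\ n\geq1.
\end{equation}

A \emph{step} of a chain is a pair $p<p'$ of consecutive points. We call it \emph{wide} if $p'\geq p+\eps_0\one$, with $\eps_0$ as in the next lemma.

\begin{lemma}\label{lem:wide}
There is $\eps_0\in(0,1/d)$ such that the following event $\mathcal W_n$ has probability tending to one: every chain $p_0<\dots<p_k$ in $\Pi\cap(0,n\one]$ with $k\geq\sqrt n$ and $\tau(p_k-p_0)\leq2k/c_d$ has at least $k/2$ wide steps.
\end{lemma}

\begin{proof}
The function $e^{-d\tau(u)}$ has integral $1$ over $\{u>0\}$. It has integral at most $d\eps_0$ over the part where some coordinate is less than $\eps_0$. So the expected number of offending chains with $k$ steps is at most $n^de^{2dk/c_d}2^k(d\eps_0)^{k/2}$. For small $\eps_0$ this is at most $n^de^{-k}$.
\end{proof}

If $p<p'$ is wide, any point of the open cube with corners $p$ and $p+\eps_0\one$ can be inserted into the chain, and this can be done at all wide steps at once. The probability that $\Sigma+y\nu$ meets this cube has the form $\phi(y-\nu\cdot p)$, where
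\begin{equation}\label{eq:phi}
\phi\geq0,\qquad\operatorname{supp}\phi\subset[-1,1],\qquad\bar\phi:=\int\phi>0.
\end{equation}

\begin{lemma}\label{lem:cell}
Assume (A). There are $c_0,p_0>0$ with the following property. For each $R\geq0$ there is $s\in(0,1)$ such that, for large $m$ and all $|z|,|z'|\leq R$,
\[
\P\Big(W\big((0,x),(1,x')\big)\leq-c_0\ \text{ whenever }|x-z|,|x'-z'|\leq s\Big)\geq p_0.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:confine} and Lemma~\ref{lem:wide}, for large $n$ and with probability at least $1/2$, a geodesic from $0$ to $n\one$ stays within distance $Cn^{2/3}$ of the diagonal and has at least $c_dn/4$ wide steps. By \eqref{eq:phi},
\[
\int_{|y|\leq Cn^{2/3}+1}\E[L_n^y-L_n]\,dy\geq\bar\phi c_dn/8.
\]
Comparing with \eqref{eq:budget}, we find $c_dn-\E L_n\geq cn^{1/3}$. Since $\E(L_n-c_dn)^2\leq Cn^{2/3}$, there are $c_0,p_0>0$ with $\P(L_n\leq c_dn-2c_0n^{1/3})\geq2p_0$ for large $n$.

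Choose $s$ so small that the error term in \eqref{eq:back} exceeds $c_0$ with probability at most $p_0$. For large $m$, the box between $(-s,z)$ and $(1+s,z')$ has volume at least $m^d$. So the weight between these two points is at most $-2c_0$ with probability at least $2p_0$. Now apply \eqref{eq:back}.
\end{proof}

\subsection{Barriers}

Set $\kappa_0=\kappa_1/16$.

\begin{lemma}\label{lem:barrier}
Assume (A). For every $M>0$, the probability of the event
\begin{equation}\label{eq:barrier}
W\big((0,x),(1,x')\big)\leq-M-\kappa_0|x|^2+\tfrac{\kappa_1}4|x'|^2\qquad\text{for all }x,x'\in E
\end{equation}
is bounded away from zero for large $m$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:unif} there is $K$ such that, with probability at least $1/2$, we have $D(u,v)\leq2(K+|x_u|+|x_v|)$ for all $u\leq v$ with times in $[0,1]$. This event is decreasing. Suppose it occurs, and consider a geodesic from $(0,x)$ to $(1,x')$. Let its greatest distance from the axis be $\rho$, attained at $w$. Splitting at $w$ shows that its weight is at most
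\[
4K+8\rho-\kappa_1|x_w-x'|^2\leq4K+8\rho-2\kappa_0\rho^2+\tfrac{\kappa_1}4|x'|^2.
\]
Since $|x|\leq\rho$, this gives the required bound if $\rho\geq R$, for a suitable $R=R(M)$.

To handle $\rho\leq R$, choose an integer $k$ with $c_0k^{2/3}\geq M+\kappa_0R^2$, and divide $[0,1]$ into $k$ equal intervals. In each one, apply Lemma~\ref{lem:cell} at scale $m/k$ to the pairs $z,z'$ in a finite net. We obtain a fixed number of decreasing events, each of probability at least $p_0$. On their intersection, every geodesic with $\rho\leq R$ has weight at most $-k\cdot c_0k^{-1/3}\leq-M-\kappa_0R^2$. The Harris inequality completes the proof.
\end{proof}

\subsection{Highways}

\begin{lemma}\label{lem:highway}
Assume (A). For every $M>0$, the following event has probability bounded away from zero for large $m$: some chain between $(0,0)$ and $(1/3,0)$ lies in $\{|x|\leq1\}$ and has weight at least $M$.
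\end{lemma}

\begin{proof}
It suffices to prove that
\begin{equation}\label{eq:upper}
\liminf_{m\to\infty}\P(L_m\geq c_dm+m^{1/3})>0.
\end{equation}
Indeed, by \eqref{eq:confine} there is then $R$ such that, with probability bounded below, the geodesic from $(0,0)$ to $(1,0)$ has weight at least $1$ and lies in $\{|x|\leq R\}$. Concatenating $k$ independent such geodesics at scale $m/(3k)$ gives a chain of weight at least $k(3k)^{-1/3}$ in $\{|x|\leq R(3k)^{-2/3}\}$, and we take $k$ large.

Suppose that the probability in \eqref{eq:upper} tends to zero along a sequence of $m$. We work along this sequence.

\medskip
1. Let $m_1\leq m/4$ and $q=\lfloor m/(2m_1)\rfloor$. Divide the diagonal into $q$ pieces of duration $m_1$ and one remaining piece. Applying Proposition~\ref{prop:cube} to the remaining piece gives
\[
\P(L_m\geq c_dm+m^{1/3})\geq\tfrac12\,\P\big(L_{m_1}\geq c_dm_1+Cm^{1/3}/q\big)^q.
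\]
It follows that $\P(D(u,v)\geq C(t_v-t_u))\to0$ for any $u,v$ that are fixed in scaled coordinates and satisfy $0<t_v-t_u\leq1/4$.

Choose $K\geq1$ with $\P(\Xi_{[-1,2]}\leq K)\geq3/4$, and let $R=CK$ be the radius in \eqref{eq:confine}. Let $k=r^4$, where $r$ is a large integer. Apply the previous conclusion on a finite $s$-net, and use \eqref{eq:back} with $s$ small in terms of $k$. We find that for large $m$, with probability at least $1/2$, we have $\Xi_{[-1,2]}\leq K$ and
\begin{equation}\label{eq:flat}
W\big((\tfrac ik,x),(\tfrac{i+1}k,x')\big)\leq\frac{C_1}{k}-\kappa_1k|x-x'|^2\qquad(0\leq i<k,\ |x|,|x'|\leq R).
\end{equation}
The constants here and below do not depend on $k$.

\medskip
2. On this event, a geodesic from $(0,0)$ to $(1,0)$ stays in $\{|x|\leq R\}$ and has weight at least $-2K$. Let $x_i$ be its position at time $i/k$, and let $W_i$ be its weight on $[i/k,(i+1)/k]$. Then $\sum_i(C_1/k-W_i)\leq C$. By \eqref{eq:flat}, the $i$th term of this sum is at least $\kappa_1k|x_{i+1}-x_i|^2$. Hence
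\[
\sum_i|x_{i+1}-x_i|\leq C,\qquad\#\{i:W_i\leq-c_0k^{-1/3}\}\leq Ck^{1/3}.
\]
Let $s_0$ be the radius given by Lemma~\ref{lem:cell} for $z=z'=0$, and put $\rho=s_0k^{-2/3}$. Group the $k$ intervals into $r^3$ runs of $r$ consecutive intervals. At most $Ck^{2/3}=Cr^{8/3}$ runs either have total movement greater than $\rho/2$ or contain an index with $W_i\leq-c_0k^{-1/3}$. So there is a run in which every $W_i>-c_0k^{-1/3}$, and all the $x_i$ lie within $\rho$ of a single point $z\in(\rho/2)\Lambda$ with $|z|\leq R+1$.

There are at most $k^C$ choices of the run and of $z$. By independence and Lemma~\ref{lem:cell} at scale $m/k$, each choice has probability at most $(1-p_0)^r$. Thus $1/2\leq r^{4C}(1-p_0)^r$, which is false for large $r$.
\end{proof}

\section{Detours}\label{sec:detours}

Give the points of $\Pi$ independent uniform marks. Let $\Gamma$ be the geodesic from $o=0$ to $o'=n\one$ with the largest sum of marks, which is almost surely unique. In this section $n=Nm$ with $N$ an integer, and we work at scale $m$. We write $\Gamma(t)=(t,X(t))$, and we let $z_j\in\Lambda$ be a point nearest to $X(j)$, chosen by a fixed rule.

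\subsection{Regularity along the geodesic}

\begin{lemma}\label{lem:perc}
Let $M\geq1$ be an integer. Let $\mathcal A$ be an event of probability at most $p<1$, determined by the points with times in $[-M,M+3]$, and let $\mathcal A_{j,z}$ be its translate by $(j,z)$. Then
\[
\E\sum_{j=0}^{N-1}|z_{j+1}-z_j|^2\leq CN,\qquad
\E\sum_{j=0}^{N-1}1_{\mathcal A_{j,z_j}}\leq\frac{CMN}{\log(1/p)},
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $W_j(z,z')$ be the supremum of $W((j,x),(j+1,x'))$ over $|x-z|,|x'-z'|\leq1$. By \eqref{eq:WD} and Lemma~\ref{lem:unif}, there is $c>0$ with $W_j(z,z')+2c|z-z'|^2\leq\O(1)$. Let $\beta=\log(1/p)/(4M+6)$. For a deterministic sequence $y_0=0,y_1,\dots,y_N$ in $\Lambda$, set
\[
S(y)=\sum_{j<N}\Big(W_j(y_j,y_{j+1})+c|y_{j+1}-y_j|^2+\beta1_{\mathcal A_{j,y_j}}\Big).
\]
The $W_j$ are independent, and the indicators are independent within each residue class of $j$ modulo $2M+3$. H\"older's inequality therefore gives
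\[
\E e^{S(y)}\leq C^N\exp\Big(-c\sum_j|y_{j+1}-y_j|^2\Big).
\]
Summing over $y$ and using Jensen's inequality, we get $\E\sup_yS(y)\leq CN$. Finally, $\sum_jW_j(z_j,z_{j+1})\geq W(o,o')$, which has mean at least $-CN^{1/3}$ by Proposition~\ref{prop:cube}.
\end{proof}

\subsection{Construction of detours}

When we discuss a fixed $j$, we translate the scaled coordinates so that $(j,z_j)$ becomes $(0,0)$.

\begin{definition}
Given $K,\eta>0$, we say that $\Gamma$ has a \emph{detour} at $j\in\{0,\dots,N-3\}$ if, in these coordinates, the following hold.
\begin{itemize}
\item[(D1)] $|X(t)|\leq K$ for $t\in[0,3]$.
\item[(D2)] There are points $p<p'$ of the chain $\Gamma$, with times in $(0,3]$, and a chain $\pi\subset\Pi\cap(p,p']$ such that $|\pi|\geq|\Gamma\cap(p,p']|-\eta m^{1/3}$.
\item[(D3)] At least $7\eta m/\bar\phi$ wide steps of $\pi$ start in the strip $\{|\nu\cdot x-(K+4)|\leq2\}$.
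\end{itemize}
\end{definition}

\begin{proposition}\label{prop:detour}
Assume (A). There are $K,\eta,\delta,N_0>0$ such that, for each $N\geq N_0$ and all sufficiently large $m$, the expected number of detours is at least $\delta N$.
\end{proposition}

\begin{proof}
We first find many windows in which $\Gamma$ is regular. We then place a barrier at each end of such a window, and gradually build a highway beside $\Gamma$ in the middle. None of the constants chosen below depends on $N$ or $m$, and $m$ is taken large after all other choices.

\medskip
1. \emph{Regular windows.} Write $h(u)=W(o,u)$ and $f(u)=W(u,o')$. Fix an integer $M\geq\max(4d,4\kappa_2/\kappa_0)$. By Lemmas~\ref{lem:unif} and~\ref{lem:perc}, we can choose $K_0$ and $N_0$ so that, for $N\geq N_0$, an expected number of at least $3N/4$ indices $j\in[M,N-M-3]$ satisfy
\[
\Xi_{[-M,M+3]}\leq K_0\quad\text{and}\quad|X(i)|\leq K_0\ \text{ for all integers }i\in[-M,M+3].
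\]
We claim that for a suitable $K$, these indices have the following two properties.
\begin{itemize}
\item[(R1)] $|X(t)|\leq K$ for $t\in[0,3]$, and $\Xi_{[1,2]}\leq K$.
\item[(R2)] For all $|x|\leq3dm^{1/3}$,
\[
h(0,x)\leq h(\Gamma(1))+K+\kappa_0|x|^2,\qquad f(3,x)\leq f(\Gamma(2))+K+\kappa_0|x|^2.
\]
\end{itemize}
Property (R1) follows from \eqref{eq:confine}. For (R2), note that $(0,x)\leq\Gamma(M)$ because $M\geq4d$. Since $\Gamma$ is a geodesic,
\begin{align*}
h(0,x)-h(\Gamma(1))&\leq W(\Gamma(1),\Gamma(M))-W\big((0,x),\Gamma(M)\big)\\
&\leq\frac{2\kappa_2}M\big(|x|^2+K_0^2\big)+C_M(K_0+|x|).
\end{align*}
This gives the first bound, as $2\kappa_2/M\leq\kappa_0/2$. The second follows in the same way, using $\Gamma(3-M)$.

\medskip
2. \emph{Gradual resampling.} Let $x_*=(K+4)\nu$, and define the cylinders
\[
B=\{\tfrac43<t\leq\tfrac53,\ |x-x_*|\leq1\},\qquad B^+=\{\tfrac76\leq t\leq\tfrac53,\ |x-x_*|\leq2\}.
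\]
Let $u_*=(\frac43,x_*)$ and $v_*=(\frac53,x_*)$. Under (R1), the geodesic $\Gamma$ avoids $B$, and there is $K_1=K_1(K)$ with
\begin{equation}\label{eq:K1}
W(\Gamma(1),\Gamma(2))-W(\Gamma(1),u_*)-W(v_*,\Gamma(2))\leq K_1.
\end{equation}
Let $\Pi'$ be an independent copy of the marked process $\Pi$. Let $\mathcal H$ be the event that $\Pi'\cap B$ contains a chain between $u_*$ and $v_*$ of weight at least $K_1$. By Lemma~\ref{lem:highway}, $\P(\mathcal H)\geq2\delta_1$ for some $\delta_1>0$.

Cut $B$ into $I$ time slices $B_1,\dots,B_I$ of equal duration. For $0\leq i\leq I$, let $\Pi^i$ be obtained from $\Pi$ by using the points of $\Pi'$ instead in $B_1\cup\dots\cup B_i$. A superscript $i$ will indicate a quantity computed in $\Pi^i$. We make this construction around each deterministic center $(j,z)$, so that every $\Pi^i$ has the law of $\Pi$. Let $\mathcal G$ be the event that $\Xi^i_{[1,2]}\leq\log I$ for all $i$. By Lemma~\ref{lem:unif}, $\P(\mathcal G^c)\leq C/I$. Hence the condition
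\begin{itemize}
\item[(R3)] $\P(\mathcal G\mid\Pi)\geq1-\delta_1$
\end{itemize}
fails with probability at most $C/(I\delta_1)$. It depends only on the points of $\Pi$ with times in $(1,2]$. By Lemma~\ref{lem:perc}, if $I$ is large then the expected number of $j$ satisfying (R1)--(R3) around $(j,z_j)$ is at least $N/2$.

By \eqref{eq:WD} and \eqref{eq:Xi}, there is a number $A=C_K\log I$ such that (R1) and $\mathcal G$ imply the following bounds, for all $i$, all $w\leq w'$ in $B^+$, and all $x\in E$:
\begin{gather}
|W^i(\Gamma(1),w)|,\ |W^i(w,\Gamma(2))|,\ |W^i(\Gamma(1),\Gamma(2))|\leq A,\label{eq:a}\\
|D^i(w,w')|\leq A\big(t_{w'}-t_w+m^{-1/10}\big)^{1/4},\label{eq:b}\\
W^i\big((1,x),w\big),\ W^i\big(w,(2,x)\big)\leq A-\tfrac{\kappa_1}4|x|^2.\label{eq:c}
\end{gather}
Set $\eta=3AI^{-1/4}$ and $s=\kappa_1/(5A)$. Since $A$ grows only logarithmically in $I$, we can now fix $I$ so large that also
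\begin{equation}\label{eq:choice}
s\leq1/6\qquad\text{and}\qquad c_ds/4\geq7\eta/\bar\phi.
\end{equation}

\medskip
3. \emph{Barriers.} Let $W^\circ$ denote weights computed in $\Pi\setminus\Gamma$, and consider one more condition.
\begin{itemize}
\item[(R4)] For all $x,x'\in E$, both $W^\circ((0,x),(1,x'))$ and $W^\circ((2,x'),(3,x))$ are at most
\[
-(K+2A+1)-\kappa_0|x|^2+\tfrac{\kappa_1}4|x'|^2.
\]
\end{itemize}
We claim that there is $\delta_2>0$ such that, for each $j$,
\begin{equation}\label{eq:fkg}
\P\big(\text{(R1)--(R4) hold at }j\big)\geq\delta_2\,\P\big(\text{(R1)--(R3) hold at }j\big).
\end{equation}
By the Mecke formula, for any $\Phi\geq0$,
\[
\E\,\Phi(\Gamma,\Pi\setminus\Gamma)=\int\E\big[\Phi(\gamma,\omega)\,1\{\Gamma(\gamma\cup\omega)=\gamma\}\big]\,d\gamma.
\]
Here $d\gamma$ is Lebesgue measure on marked chains of all lengths in $(o,o']$, and $\omega$ is an unconditioned marked Poisson process. Fix $\gamma$, which determines $z_j$, and condition on $\omega$ outside the slabs $0<t\leq1$ and $2<t\leq3$. On the event $\{\Gamma(\gamma\cup\omega)=\gamma\}$, the values $h(\Gamma(1))$ and $f(\Gamma(2))$ can be read off from $\gamma$. So on this event (R1)--(R3) are decided by what we have conditioned on. This event and (R4) are both decreasing in the remaining points of $\omega$. By Lemma~\ref{lem:barrier}, its reflection in time, and independence of the two slabs, $\omega$ satisfies (R4) with probability at least some $\delta_2>0$. The Harris inequality gives \eqref{eq:fkg}.

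\medskip
4. \emph{A near tie.} Suppose that (R1)--(R4), $\mathcal G$ and $\mathcal H$ all hold. Define
\[
Z_i=W(o,o')-\max_{v\in B}\big\{W^i(o,v)+W^i(v,o')\big\}.
\]
Then $Z_0\geq0$, while $Z_I\leq0$ by $\mathcal H$ and \eqref{eq:K1}.

We claim that $Z_i\geq Z_{i-1}-\eta$. Take a chain attaining the maximum for $\Pi^i$. If it has no point in $B_i$, then it is also available in $\Pi^{i-1}$. Otherwise, let $u$ and $u'$ be its first and last points in $B_i$. Delete $u$, and replace the part in $(u,u']$ by a longest chain of $\Pi^{i-1}$ in $(u,u']$. The result is a chain of $\Pi^{i-1}$ that splits at $u\in B$. By \eqref{eq:b}, the loss in weight is at most
\[
m^{-1/3}+2A\big(\tfrac1{3I}+m^{-1/10}\big)^{1/4}\leq\eta,
\]
which proves the claim.

Let $i$ be the first index with $Z_i\leq\eta$. If $i>0$, then $Z_i>0$. In that case every chain of $\Pi^i$ with a point in $B$ is strictly shorter than $\Gamma$, and every other chain was already present in $\Pi$. So in all cases $\Gamma$ is also the selected geodesic of $\Pi^i$. Let $v\in B$ attain the maximum in $Z_i$, and let $\pi^-$ and $\pi^+$ be geodesics in $\Pi^i$ from $o$ to $v$ and from $v$ to $o'$.

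\medskip
5. \emph{The near tie is a detour.} We first show that $\pi^-$ contains a point of the chain $\Gamma$ with time in $(0,1]$. Suppose not, and let $x,x'$ be the positions of $\pi^-$ at times $0$ and $1$. Since $(0,x)\leq v$, we have $|x|\leq3dm^{1/3}$. By (R2), (R4) and \eqref{eq:c},
\[
W^i(o,v)\leq h(0,x)+W^\circ\big((0,x),(1,x')\big)+W^i\big((1,x'),v\big)\leq h(\Gamma(1))-A-1.
\]
This is impossible, because \eqref{eq:a} gives
\begin{equation}\label{eq:hv}
W^i(o,v)\geq h(\Gamma(1))-A.
\end{equation}
So $\pi^-$ contains such a point $p$. In the same way, $\pi^+$ contains a point $p'$ of $\Gamma$ with time in $(2,3]$. Let $\pi=(\pi^-\cup\pi^+)\cap(p,p']$. Since $\Gamma$ is a geodesic in $\Pi^i$, the chain $\pi^-\cup\pi^+$ has no more points than $\Gamma$ in $(o,p]$ or in $(p',o']$. As $Z_i\leq\eta$, condition (D2) holds in $\Pi^i$.

Next we show that $\pi^-$ stays within distance $1$ of $x_v$ during $[t_v-s,t_v]$. Otherwise it passes, during this interval, through a point $w\in B^+$ with $|x_w-x_v|=1$. By \eqref{eq:a},
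\[
W^i(o,w)\leq W^i(o,\Gamma(2))-W^i(w,\Gamma(2))\leq h(\Gamma(1))+2A.
\]
By \eqref{eq:WD} and \eqref{eq:b}, $W^i(w,v)\leq A-\kappa_1/s=-4A$. Adding these bounds contradicts \eqref{eq:hv}.

So the final stretch of $\pi^-$, of duration $s$, lies in $B^+$. It is a geodesic, so its weight is at least $-A-\kappa_2/s$, and for large $m$ it has at least $c_dsm/2\geq\sqrt n$ steps. If $\Pi^i$ satisfies $\mathcal W_n$, then at least half of these steps are wide, and (D3) follows from \eqref{eq:choice}. Condition (D1) is part of (R1).

\medskip
6. \emph{Counting.} Let $\mathcal R_{j,z}$ be the event that $z_j=z$ and (R1)--(R4) hold at $j$. Let $\mathcal D_{j,z}$ be the event that $z_j=z$ and that either $\Gamma$ has a detour at $j$ or $\mathcal W_n$ fails. On $\mathcal R_{j,z}$ we have $\P(\mathcal G\cap\mathcal H\mid\Pi)\geq\delta_1$. On $\mathcal R_{j,z}\cap\mathcal G\cap\mathcal H$, we have shown that some $\Pi^i$ belongs to $\mathcal D_{j,z}$. Each $\Pi^i$ has the law of $\Pi$, so
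\[
(I+1)\,\P(\mathcal D_{j,z})\geq\delta_1\P(\mathcal R_{j,z}).
\]
Sum over $z$ and $j$ and use \eqref{eq:fkg}. The expected number of detours is at least
\[
\frac{\delta_1\delta_2N}{2(I+1)}-N\,\P(\mathcal W_n^c),
\]
and Lemma~\ref{lem:wide} completes the proof.
\end{proof}

\section{Proof of main result}\label{sec:proof}

It remains to add up the gains from detours on many scales, and to compare the total with \eqref{eq:budget}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (A), and take $K,\eta,\delta,N_0$ from Proposition~\ref{prop:detour}. Fix an integer $G\geq N_0$ with $G^{2/3}>2K+7$. By \eqref{eq:confine} there is $R$ such that the event $\Omega$, that $\Gamma$ stays within distance $Rn^{2/3}$ of the diagonal, has probability at least $1-\delta/2$ for large $n$.

Fix $J\geq1$, let $n$ be large, and consider the scales $m_k=n/G^k$ for $1\leq k\leq J$. There are at most $G^k$ detours at scale $m_k$, so their expected number on $\Omega$ is at least $\delta G^k/2$. At each scale, keep only the detours whose index $j$ lies in a most frequent residue class modulo $3$. If $N_k$ is the number kept, then
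\begin{equation}\label{eq:kept}
\E[N_k;\Omega]\geq\delta G^k/6.
\end{equation}

With a kept detour at scale $m$ and index $j$, associate the time window $(jm,(j+3)m]$ and the interval
\[
Y=\big\{y\in\R:\ |ym^{-2/3}-\nu\cdot z_j-(K+4)|\leq3\big\},
\]
which has length $6m^{2/3}$. By (D1), for every $y\in Y$ and every point $v$ of the curve $\Gamma$ in this window,
\begin{equation}\label{eq:dist}
m^{2/3}\leq y-\nu\cdot v\leq(2K+7)m^{2/3}.
\end{equation}
By the choice of $G$, the ranges in \eqref{eq:dist} are disjoint for different scales. Kept windows of the same scale are disjoint by construction. Hence, for any fixed $y$, the kept detours with $y\in Y$ have pairwise disjoint windows.

We may therefore substitute all of these detours into $\Gamma$ at once, and then insert points of $\Sigma+y\nu$ into their wide steps. By (D2),
\[
\E[L_n^y-L_n\mid\Pi]\geq\sum_{\text{kept detours}}1_{\{y\in Y\}}\Big(\sum_p\phi(y-\nu\cdot p)-\eta m^{1/3}\Big),
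\]
where $p$ runs over the starting points of the wide steps in (D3). For each such $p$, the function $\phi(\cdot-\nu\cdot p)$ is supported in $Y$. So, after integration in $y$, a detour at scale $m$ contributes at least $7\eta m-6\eta m=\eta m$.

On $\Omega$, \eqref{eq:dist} shows that every interval $Y$ lies in $\{|y|\leq R'n^{2/3}\}$, where $R'=R+2K+7$. Using $L_n^y\geq L_n$ off $\Omega$, and then \eqref{eq:kept}, we obtain
\[
\int_{|y|\leq R'n^{2/3}}\E[L_n^y-L_n]\,dy\geq\sum_{k=1}^J\frac{\delta G^k}6\,\eta m_k=\frac{J\delta\eta}6\,n.
\]
By \eqref{eq:budget}, the left side is at most $2CR'n$. None of $C,R',\delta,\eta$ depends on $J$, so this is false for large $J$. Hence (A) fails, and since $g_\lambda(\one)\geq c_d$, we conclude that $g_\lambda(\one)>c_d$.
\end{proof}

\section{Discussion and future work}

We have shown that the critical strength of a hyperplane source in the longest chain problem is zero in every dimension. For $d=2$ the argument also gives a proof of~\cite[Theorem 1]{BSS} that uses no exact solvability. Several questions are not addressed here.
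\begin{itemize}
\item \textbf{Size of the effect:} Our proof is by contradiction and gives no explicit lower bound on $g_\lambda-g$. For $d\geq3$ the fluctuation exponent is believed to be less than $1/3$. The scaling argument then suggests that $g_\lambda-g$ behaves like a power of $\lambda$, in contrast with the infinite order transition in the plane~\cite{SSZ}.
\item \textbf{Continuum limit:} It would be interesting to extend the continuum limits of~\cite{Calder,CEH} to sources on curved hypersurfaces. Theorem~\ref{thm:main} suggests that, for every positive strength, the Hamilton-Jacobi equation must be supplemented by an interface condition involving $g_\lambda$.
\item \textbf{Lattice models:} Section~\ref{sec:fluct} uses the invariance of $\Pi$ under volume preserving diagonal maps, which also supplies the curvature bounds \eqref{eq:curv}. DLPP on $\Z^d$ has no such symmetry, and we do not prove the lattice analogue of Theorem~\ref{thm:main}.
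\end{itemize}

\appendix

\section{Proof of Lemma \ref{lem:unif}}

\begin{proof}
Constants may depend on $J$. Write $\Delta t=t_v-t_u$. Let $\Xi(\rho)$ be the supremum of $|D(u,v)|/(\Delta t+m^{-1/10})^{1/4}$ over $u\leq v$ with times in $J$ and $|x_u|,|x_v|\leq\rho$. Since $\Xi_J\leq1+\sup_{k\geq1}(\Xi(2^k)-2^{k-1})$, it suffices to prove that
\begin{equation}\label{eq:goal}
\E e^{\theta\Xi(\rho)}\leq C_\theta\rho^{C}\qquad(\theta>0,\ \rho\geq2).
\end{equation}
All points below have times within $2$ of $J$ and positions of size at most $C\rho$. For each fixed pair $u\leq v$, Proposition~\ref{prop:cube} gives
\begin{equation}\label{eq:onepoint}
|D(u,v)|\leq\O\big((\Delta t+1/m)^{1/3}\big).
\end{equation}

\medskip
1. Round the box $(u,v]$ inward and outward to the unscaled grid $m^{-d}\Z^d$. This changes $g(v-u)$ by at most a constant, and $L$ is monotone under inclusion of boxes. There are at most $(m\rho)^C$ grid boxes. By \eqref{eq:onepoint} there is a random variable $Y$ such that, for all pairs at once,
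\[
|D(u,v)|\leq Y(\Delta t+1/m)^{1/3},\qquad\E e^{\theta Y}\leq C_\theta(m\rho)^C.
\]
This proves \eqref{eq:goal} if $\rho\geq m^{1/100}$ or if $m$ is bounded. Assume from now on that $m$ is large and $\rho<m^{1/100}$. Then $Y':=m^{-1/120}Y\leq\O(1)$ by Jensen's inequality, and
\begin{equation}\label{eq:short}
|D(u,v)|\leq CY'm^{-1/40}\qquad\text{whenever }\Delta t\leq100m^{-1/10}.
\end{equation}

\medskip
2. Let $j_1$ be the largest integer with $8^{-j_1}\geq m^{-1/10}$, and let $G_j=8^{-j}\Z\times4^{-j}\Lambda$. For $0\leq j\leq j_1$, let $Y_j$ be the maximum of $2^j|D|$ over ordered pairs in $G_j\cup G_{j+1}$ with time difference at most $C8^{-j}$. There are at most $(2^j\rho)^C$ such pairs. By \eqref{eq:onepoint} and H\"older's inequality, $Y''=\sum_j2^{-j/4}Y_j$ satisfies $\E e^{\theta Y''}\leq C_\theta\rho^C$.

Suppose that $\Delta t>100m^{-1/10}$, and let $j_0\geq0$ be the least integer with $8^{-j_0}\leq\Delta t/8$. Then $j_0\leq j_1$. For $j_0\leq j\leq j_1$, choose $u_j,v_j\in G_j$ within spatial distance $4^{-j}$ of the line through $u$ and $v$, such that $t_{u_j}-t_u$ and $t_v-t_{v_j}$ lie in $[8^{-j},2\cdot8^{-j})$. For large $m$ the sequence
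\[
u,\ u_{j_1},\dots,u_{j_0},\ v_{j_0},\dots,v_{j_1},\ v
\]
is increasing. By \eqref{eq:curv}, for each consecutive pair and for the pair of endpoints,
\[
D-W=\frac{c_d}{2d}\,\frac{|\text{displacement}|^2}{\text{duration}}+O(m^{-1/10}).
\]
Sum these quantities along the sequence and subtract the one for the endpoints. The terms involving the slope of the line cancel, and what remains is at most
\[
C\sum_{j\geq j_0}16^{-j}8^j+Cm^{-1/10}\log m\leq C(\Delta t)^{1/4}.
\]
By \eqref{eq:short}, the sum of $|D|$ over consecutive pairs is at most $C(Y'+Y'')(\Delta t)^{1/4}$. Superadditivity of $W$ now gives
\[
D(u,v)\geq-C(1+Y'+Y'')(\Delta t)^{1/4}.
\]
For the matching upper bound, place the $u_j$ before $u$ and the $v_j$ after $v$, at the same distances. Apply the same argument to the sequence $u_{j_0},\dots,u_{j_1},u,v,v_{j_1},\dots,v_{j_0}$, and use $D(u_{j_0},v_{j_0})\leq2^{-j_0}Y_{j_0}$. Together with \eqref{eq:short}, this proves \eqref{eq:goal}.
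\end{proof}

\end{document}
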